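\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\calP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\1}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Qeff}{Q_{\mathrm{eff}}}

\begin{document}

\title[One-point densities of planar $\beta$-ensembles]{Sharp bounds and scaling limits for the one-point density of planar $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the one-point density of a planar Coulomb gas in a Hele-Shaw potential is at most $\max\{1,\beta\}$ times the equilibrium density, up to a lower order term, and that its microscopic Lipschitz constant is $O(\sqrt\beta\max\{1,\beta\})$. Both estimates hold for all $\beta>0$ and are sharp. For $\beta\le1$, where $\beta=1$ is the determinantal case, we prove that the gas is negatively correlated in every external potential. In this range we deduce that the microscopic scaling limits are unique and universal, in the bulk and at a regular boundary.
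\end{abstract}

\maketitle

\section{Introduction and main results}

Let $Q:\C\to\R\cup\{+\infty\}$ be lower semicontinuous and finite on a set of positive area, with $Q(z)/\log|z|\to\infty$ as $z\to\infty$. Put $dA=dx\,dy/\pi$. The Coulomb gas $\{z_j\}_1^n$ at inverse temperature $\beta>0$ has law proportional to
\[
\prod_{j<k}|z_j-z_k|^{2\beta}\prod_{j}e^{-\beta nQ(z_j)}\,dA(z_j).
\]
We write $R_{n,k}^\beta$ for its $k$-point function with respect to $dA$, and $R_n^\beta=R_{n,1}^\beta$. The main examples are the \emph{Hele-Shaw potentials}. These equal $\Delta|z|^2$ plus a harmonic function on a closed set $\Sigma$, and $+\infty$ elsewhere. Here $\Delta>0$ is a constant.

Let $\sigma$ be the equilibrium measure and $S=\supp\sigma$ the droplet. When $Q$ is $C^2$ near $S$ we have $d\sigma=\partial\dbar Q\,\1_S\,dA$, and for a suitable constant the continuous function
\[
\check Q(z)=\int\log|z-w|^2\,d\sigma(w)+\mathrm{const}
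\]
satisfies $\check Q=Q$ on $S$ and $\check Q\le Q$ almost everywhere; see \cite{ST}. We put $\Qeff=Q-\check Q$.

For Hele-Shaw potentials with $S\subset\operatorname{Int}\Sigma$, Ameur and Troedsson \cite{AT}, building on \cite{A,T1}, proved that
\[
R_n^\beta\le C^\beta(1+\beta^{-2})\,n\Delta\min\{1,ne^{-n\beta\Qeff}\}.
\]
Their main result is that for $\beta\ge1/2$ the function $R_n^\beta$ has Lipschitz constant at most $C^\beta(n\Delta)^{3/2}$ away from $\partial\Sigma$. This gives subsequential microscopic limits, whose uniqueness they left open. Thoma \cite{T2} later proved the bound $C^{1+\beta}ne^{-n\beta\Qeff}$ for general potentials, which has the form conjectured in \cite{AT}.

We find the optimal versions of these estimates. Call $Q$ \emph{$\Delta$-regular} in an open disc if it is there the sum of a harmonic function and a $C^2$ function whose Hessian has operator norm at most $2\Delta$. A Hele-Shaw potential is $\Delta$-regular in every disc contained in $\Sigma$. A potential which is $C^2$ near $p$ is $\Delta$-regular in a small disc about $p$ for any $\Delta>|\partial\dbar Q(p)|$. Throughout,
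\[
\beta_+=\max\{1,\beta\}.
\]

\begin{thm}[Upper bound]\label{upper}
Let $n\ge1$, $\beta>0$ and $0<\eta\le\infty$. If $Q$ is $\Delta$-regular in $D(p,\eta)$, then
\begin{equation}\label{loc}
R_n^\beta(p)\le\beta_+\Big(n\Delta+\frac2{\beta\eta^2}\Big).
\end{equation}
If the hypothesis holds for every $p\in S$, then
\[
R_n^\beta(z)\le\beta_+\Big(n\Delta+\frac2{\beta\eta^2}\Big)e^{-n\beta\Qeff(z)},\qquad z\in\C.
\]
\end{thm}

\begin{thm}[Equicontinuity]\label{equi}
Let $n\ge1$ and $\beta>0$. If $Q$ is $\Delta$-regular in $D(p,\eta)$, then $R_n^\beta$ is $C^1$ there and, with an absolute constant $C$,
\[
|\nabla R_n^\beta(p)|\le C\,\frac{\beta_+}\beta\,(\beta n\Delta+\eta^{-2})^{3/2}.
\]
In particular $|\nabla R_n^\beta(p)|\le 3C\beta_+\sqrt\beta\,(n\Delta)^{3/2}$ as soon as $\beta n\Delta\eta^2\ge1$.
\end{thm}

For every $\beta$, the constant $\beta_+$ in Theorem \ref{upper} and the order $\beta_+\sqrt\beta$ in Theorem \ref{equi} are best possible; see Section \ref{concl}. For $\beta\le1$ both theorems rest on the following inequality, which needs no smoothness of $Q$.

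\begin{thm}[Negative correlations]\label{neg}
If $0<\beta\le1$, then
\[
R_{n,k}^\beta(w_1,\dots,w_k)\le R_n^\beta(w_1)\cdots R_n^\beta(w_k).
\]
\end{thm}

The inequality fails in general for each $\beta>1$. It also leads to uniqueness of scaling limits.

\begin{thm}[Scaling limits]\label{limits}
For $0<\beta\le1$ there are point processes $\calP^\beta_{\rm bulk}$ and $\calP^\beta_{\rm edge}$, depending only on $\beta$, with the following properties.
\begin{enumerate}
\item[(i)] Suppose that $Q$ is $C^2$ near $S$, that $p_n\to p\in\operatorname{Int}S$, and that $\Delta:=\partial\dbar Q(p)>0$. Then $\{\sqrt{n\Delta}(z_j-p_n)\}_1^n$ converges in law to $\calP^\beta_{\rm bulk}$, which has density $1$.
\item[(ii)] Suppose that $Q$ is a Hele-Shaw potential, that $S\subset\operatorname{Int}\Sigma$, and that $\partial S$ consists of finitely many disjoint regular analytic Jordan curves. Let $e^{i\theta}$ be the outer normal at $p\in\partial S$. Then $\{e^{-i\theta}\sqrt{n\Delta}(z_j-p)\}_1^n$ converges in law to $\calP^\beta_{\rm edge}$.
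\end{enumerate}
In both cases the rescaled one-point functions converge locally uniformly.
\end{thm}

For $\beta>1$ we obtain only subsequential limits, and their uniqueness remains open.

\begin{rem}
At $\beta=1$, Theorem \ref{neg} is Hadamard's inequality, and bulk and edge universality are known \cite{AHM,HW}. The perturbative calculations in \cite{J,CFTW} indicate that oscillations of the pair correlation and of the edge density set in at $\beta=1$. Averaged density bounds for Laughlin-type states are proved in \cite{LRY}.

For the gas in a disc and all $\beta$, Lebl\'e \cite{L2} showed that bulk limit points are translation invariant, and asked whether they are unique, at least for small $\beta$. Boursier and Lebl\'e \cite{BL} recently established a fluid phase, with regularity and decay of the infinite-volume two-point function. We have seen only part of that paper. In the temperature range it covers, it may overlap with Theorem \ref{limits}(i) and Corollary \ref{ward}.
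\end{rem}

\subsubsection*{Plan of this paper}
Section \ref{disc} proves negative correlation on a finite set, using a maximum principle in which $1-\beta$ plays the part of time. Section \ref{comp} turns this into a comparison principle and proves Theorem \ref{neg}. Theorems \ref{upper}, \ref{equi} and \ref{limits} are proved in Sections \ref{secup}, \ref{seceq} and \ref{seclim}. Section \ref{concl} treats sharpness and Ward's equation.

\section{Negative correlations on a finite set}\label{disc}

Fix integers $2\le n\le m$, distinct points $z_1,\dots,z_m\in\C$ and $h\in\R^m$. Give each $\xi\in\{0,1\}^m$ with $\sum\xi_j=n$ a probability proportional to
\begin{equation}\label{wt}
e^{\beta L(\xi)+h\cdot\xi},\qquad L(\xi)=\sum_{j\ne k}\xi_j\xi_k\log|z_j-z_k|.
\end{equation}

\begin{thm}\label{ray}
If $0<\beta\le1$, then $\E[\xi_1\xi_2]\le\E[\xi_1]\,\E[\xi_2]$.
\end{thm}

In this section, constants may depend on $m$.

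\subsection{Splitting the logarithmic kernel}
We write the kernel as a positive semidefinite kernel which annihilates a prescribed vector, plus the effect of an infinitesimal motion of the points. Let $d_-$ and $d_+$ be the least and greatest of the distances $|z_j-z_k|$, $j\ne k$.

\begin{lem}\label{split}
Let $a\in\R^m$ and $0<\eps\le1/2$, and put $\Lambda=2\log(2d_+/(\eps^2d_-))$. There are a bounded set $\Omega\subset\C$, a bounded measurable map $b:\Omega\to\R^m$ with $a\cdot b\equiv0$, a vector $\tau\in\C^m$ and a real number $\kappa$ such that for all $j\ne k$,
\begin{equation}\label{spl}
-\log|z_j-z_k|=\int_\Omega b_jb_k\,dA-\re\frac{\tau_j-\tau_k}{z_j-z_k}+\kappa+O(\eps).
\end{equation}
The implied constant depends only on $m$. Moreover $\int_\Omega b_j^2\,dA\le\Lambda$ and $|\tau_j-\tau_k|\le\Lambda|z_j-z_k|$.
\end{lem}

\begin{proof}
Assume $z_1=0$. Put $R=d_+/\eps$, $r=\eps d_-$ and
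\[
\Omega=D(0,R)\setminus\bigcup_jD(z_j,r),\qquad g_j(w)=\frac1{w-z_j}.
\]
Then $\int_\Omega|g_j|^2\,dA\le2\log(2R/r)=\Lambda$. The Cauchy--Pompeiu formula, applied to $\log|w-z_k|^2$, gives for $j\ne k$
\[
\int_{D(0,R)}g_j\bar g_k\,dA=\log(R^2-z_j\bar z_k)-2\log|z_j-z_k|.
\]
Each removed disc contributes $O(\eps)$ to this integral. Hence
\[
\tfrac12\re\int_\Omega g_j\bar g_k\,dA=\log R-\log|z_j-z_k|+O(\eps).
\]

Choose a measurable unimodular function $\omega$ such that $\omega\sum a_jg_j$ is purely imaginary, and set
\[
b_j=\re(\omega g_j),\qquad\tau_j=\tfrac12\int_\Omega\omega^2g_j\,dA.
\]
Then $a\cdot b=0$ and $2b_jb_k=\re(g_j\bar g_k)+\re(\omega^2g_jg_k)$. Since $g_jg_k=(g_j-g_k)/(z_j-z_k)$, we have
\[
\frac{\tau_j-\tau_k}{z_j-z_k}=\tfrac12\int_\Omega\omega^2g_jg_k\,dA.
\]
This gives \eqref{spl} with $\kappa=-\log R$, and the bound on $\tau$ follows by Cauchy--Schwarz.
\end{proof}

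\subsection{Proof of Theorem \ref{ray}}
Let $Z_0$ be the sum of the weights \eqref{wt}. Let $Z_1$, $Z_2$ and $Z_{12}$ be the sums restricted to $\xi_1=1$, to $\xi_2=1$, and to $\xi_1=\xi_2=1$. Denote the corresponding expectations by $\E_0,\E_1,\E_2,\E_{12}$, and put $m_i=\E_i\xi\in\R^m$. Define
\[
F(\beta,z,h)=\log\frac{Z_0Z_{12}}{Z_1Z_2},\qquad\mathcal D=\E_0+\E_{12}-\E_1-\E_2.
\]
We must show that $F\le0$. This holds at $\beta=1$, where \eqref{wt} is determinantal with a Hermitian kernel.

Write $\partial_b$ for differentiation in $h$ along $b\in\R^m$, and $\partial_\tau$ for differentiation in $z$ along $\tau\in\C^m$. Then
\[
\partial_\beta F=\mathcal D[L],\qquad\partial_bF=\mathcal D[b\cdot\xi],\qquad
\partial_\tau F=\beta\,\mathcal D\Big[\sum_{j\ne k}\xi_j\xi_k\re\frac{\tau_j-\tau_k}{z_j-z_k}\Big],
\]
and
\[
\partial_b^2F=\mathcal D[(b\cdot\xi)^2]-(b\cdot m_0)^2-(b\cdot m_{12})^2+(b\cdot m_1)^2+(b\cdot m_2)^2.
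\]
If $b\cdot(m_1-m_0)=0$, then $\partial_bF=b\cdot(m_{12}-m_2)$, so
\begin{equation}\label{second}
\mathcal D[(b\cdot\xi)^2]=\partial_b^2F+b\cdot(m_{12}+m_2)\,\partial_bF.
\end{equation}

Fix $\beta_0\in(0,1)$ and $\eps\in(0,1/2]$. At a given point $(\beta,z,h)$ with $\beta_0\le\beta\le1$, apply Lemma \ref{split} with $a=m_1-m_0$, and put $c_j=\int_\Omega b_j^2\,dA$. Multiply \eqref{spl} by $\xi_j\xi_k$, sum over $j\ne k$, and apply $\mathcal D$. The term with $\kappa$ drops out because $\sum\xi_j$ is constant. Using $\xi_j^2=\xi_j$ and \eqref{second}, we get
\begin{equation}\label{pde}
-\partial_\beta F\le\mathcal LF+C_1\eps,
\end{equation}
where $C_1=C_1(m)$ and
\[
\mathcal L=\int_\Omega\big(\partial_{b(w)}^2+b(w)\cdot(m_{12}+m_2)\,\partial_{b(w)}\big)\,dA(w)-\partial_c-\beta^{-1}\partial_\tau.
\]
The coefficients are frozen at the given point, so no regularity of them is needed. If a $C^2$ function $G$ of $(z,h)$ has a maximum at that point, then $\mathcal LG\le0$ there.

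To force a maximum to exist, let
\[
\Phi=1+|h|^2+\sum_{j<k}\log^2|z_j-z_k|.
\]
Both $F$ and $\Phi$ are invariant under translations of $z$, and the sublevel sets of $\Phi$ are compact modulo translations. Also $|F|\le C\sqrt\Phi$ and $\Lambda\le C_\eps\sqrt\Phi$. The bounds in Lemma \ref{split} give
\[
|\mathcal L\Phi|\le C\beta_0^{-1}\Lambda\sqrt\Phi\le M\Phi,\qquad M=M(m,\beta_0,\eps).
\]
For $\delta>0$, the function
\[
G=F-\delta e^{(M+1)(1-\beta)}\Phi-C_1\eps(1-\beta)
\]
therefore attains its maximum over all $z$, $h$ and $\beta\in[\beta_0,1]$.

Suppose the maximum occurs at some $\beta<1$. There $\partial_\beta G\le0$ and $\mathcal LG\le0$. But \eqref{pde} gives
\[
-\partial_\beta G-\mathcal LG\le-\delta e^{(M+1)(1-\beta)}\big((M+1)\Phi-\mathcal L\Phi\big)<0,
\]
a contradiction. So the maximum occurs at $\beta=1$, and $G\le0$ everywhere. Letting $\delta\to0$ and then $\eps\to0$ gives $F\le0$. \qed

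\subsection{Increasing functions}
We use the following theorem of Feder and Mihail \cite{FM}; see also \cite[Section 4]{BBL}. Consider a class of laws on finite cubes $\{0,1\}^m$, closed under conditioning on a coordinate. Suppose that under each law $\sum\xi_j$ is constant and the coordinates have pairwise non-positive covariances. Then under each law, every $\xi_j$ has non-positive covariance with every increasing function of the other coordinates.

Conditioning \eqref{wt} on $\xi_j$ deletes $z_j$ and possibly changes $h$ and $n$, and the cases $n\le1$ are trivial. So for $\beta\le1$ and $\Psi$ an increasing function of $(\xi_k)_{k\ne j}$,
\begin{equation}\label{fm}
\E[\Psi\mid\xi_j=1]\le\E[\Psi\mid\xi_j=0].
\end{equation}

\section{A comparison principle}\label{comp}

Say that a non-zero absolutely continuous measure $\mu$ has \emph{order $n$} if $\int(1+|z|)^{2\beta(n-1)}d\mu<\infty$. With $\Pi_n=\prod_{j<k}(z_j-z_k)$, the \emph{$(n,\mu)$-gas} is the law proportional to $|\Pi_n|^{2\beta}\mu^{\otimes n}$, and $\E_{n,\mu}$ is its expectation. Its one-point function with respect to $\mu$ is
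\[
K_n(x;\mu)=n\,\frac{\int|\Pi_n(x,\cdot)|^{2\beta}\,d\mu^{\otimes(n-1)}}{\int|\Pi_n|^{2\beta}\,d\mu^{\otimes n}},
\]
which is continuous on all of $\C$. Thus $R_n^\beta=K_n(\cdot\,;\mu)e^{-\beta nQ}$ when $\mu=e^{-\beta nQ}dA$. Given a particle at $y$, the others form the $(n-1,\mu^y)$-gas, where $\mu^y=|\cdot-y|^{2\beta}\mu$.

Below, $f\ge0$ is continuous with compact support, $X=\sum f(z_j)$, and $\phi$ is continuous and increasing. For $\mu_t=\mu+t\lambda$, direct differentiation gives (with $K_0=0$)
\begin{align}
\frac d{dt}\log K_n(x;\mu_t)&=\int\big(|x-y|^{2\beta}K_{n-1}(y;\mu_t^x)-K_n(y;\mu_t)\big)\,d\lambda(y),\label{d1}\\
\frac d{dt}\E_{n,\mu_t}\phi(X)&=\int K_n(y;\mu_t)\big(\E_{n-1,\mu_t^y}\phi(X+f(y))-\E_{n,\mu_t}\phi(X)\big)\,d\lambda(y).\label{d2}
\end{align}

\begin{lem}\label{cmp}
Let $\beta\le1$ and $1\le k\le n$. Let $\mu$ and $\nu$ have orders $n$ and $k$, and let $P\not\equiv0$ be a polynomial of degree at most $n-k$ with $|P|^{2\beta}\mu\le\nu$. Then:
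\begin{enumerate}
\item[(i)] $|P(x)|^{2\beta}K_k(x;\nu)\le K_n(x;\mu)$ for all $x\in\C$.
\item[(ii)] If $|P|^{2\beta}\mu=\nu$ on $\{f>0\}$, then $\E_{k,\nu}\phi(X)\le\E_{n,\mu}\phi(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a finitely supported $\mu$ and $y\notin\supp\mu$, inequality \eqref{fm} for $\mu+\delta_y$ reads
\begin{equation}\label{one}
\E_{n-1,\mu^y}\phi(X)\le\E_{n,\mu}\phi(X).
\end{equation}
The integrands are continuous, so \eqref{one} extends to compactly supported $\mu$ by weak approximation. It then extends to all $\mu$ of order $n$ by truncation. Taking $\phi(t)=t$ gives
\begin{equation}\label{two}
|x-y|^{2\beta}K_{n-1}(x;\mu^y)\le K_n(x;\mu)
\end{equation}
on the support of $\mu$. Adding a small Gaussian to $\mu$ and passing to the limit shows that \eqref{two} holds for all $x$.

Letting $y\to\infty$ shows that both sides of \eqref{one} and \eqref{two} compare in the same way with $|\cdot-y|$ replaced by $1$. We apply these inequalities once for each zero of $P$, and $n-k-\deg P$ times with $y=\infty$. This proves the lemma for $\nu=|P|^{2\beta}\mu$.

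It remains to enlarge this measure. By \eqref{d1} and \eqref{two}, adding mass decreases $K_k$. By \eqref{d2} and \eqref{one}, adding mass on $\{f=0\}$ decreases $\E\phi(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neg}]
Apply (i) with $P=\prod_{j<k}(\cdot-w_j)$, $\nu=|P|^{2\beta}\mu$ and $n-k+1$ particles. This gives
\[
R^\beta_{n,k}(w_1,\dots,w_k)\le R^\beta_{n,k-1}(w_1,\dots,w_{k-1})\,R_n^\beta(w_k),
\]
and we conclude by induction.
\end{proof}

\section{Upper bound}\label{secup}

\subsection{The case $\beta\ge1$}
Here we use a Pauli principle in $L^q$.

\begin{lem}\label{pauli}
If $\beta\ge1$, then
\[
K_n(x;\mu)\le\sup\Big\{|P(x)|^{2\beta}\,;\ \deg P<n,\ \int|P|^{2\beta}d\mu\le1\Big\}.
\]
\end{lem}

\begin{proof}
Put $q=2\beta\ge2$, with conjugate exponent $q'$. We claim that for antisymmetric $F\in L^q(\mu^{\otimes n})$ and $\kappa\in L^{q'}(\mu)$,
\begin{equation}\label{pa}
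n\Big\|\int F(z_1,\cdot)\kappa(z_1)\,d\mu(z_1)\Big\|_q^q\le\|\kappa\|_{q'}^q\|F\|_q^q.
\end{equation}
By density we may assume that $\kappa$ has no zeros and $\|\kappa\|_{q'}=1$. Replace $\mu$ by $|\kappa|^{q'}\mu$, and multiply $F$ by $\prod_j\kappa(z_j)|\kappa(z_j)|^{-q'}$. This reduces the claim to the case where $\mu$ is a probability measure and $\kappa=1$.

Let $E_j$ denote integration in $z_j$, and let $\mathcal A$ be the antisymmetrizing projection. For antisymmetric $F$ and $j\ne k$ we have $E_jE_kF=0$, so the functions $E_jF$ are orthogonal in $L^2$. Bessel's inequality gives $n\|E_1F\|_2^2\le\|F\|_2^2$. Thus $E_1\mathcal A$ has norm at most $n^{-1/2}$ on $L^2$, and at most $1$ on $L^\infty$. By the Riesz--Thorin theorem its norm on $L^q$ is at most $n^{-1/q}$. This is \eqref{pa}.

By Hahn--Banach there is $\kappa$ such that $P(x)=\int P\kappa\,d\mu$ whenever $\deg P<n$, with $\|\kappa\|_{q'}^q$ equal to the supremum in the lemma. Now take $F=\Pi_n$.
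\end{proof}

\subsection{The case $\beta\le1$}
Here we compare with a conformally invariant gas in the unit disc $\mathbb D$.

\begin{lem}\label{hyp}
Let $\beta\le1$, $s\ge0$ and $\lambda=(1-|z|^2)^s\1_{\mathbb D}\,dA$. If $F\not\equiv0$ is holomorphic near $\overline{\mathbb D}$ and $\mu\ge|F|^{2\beta}\lambda$ has order $n$, then
\[
|F(0)|^{2\beta}K_n(0;\mu)\le(s+2)/\beta.
\]
\end{lem}

\begin{proof}
Let $\rho_N$ be the one-point function of the $(N,\lambda)$-gas with respect to $dA$. By Lemma \ref{cmp} it increases with $N$ to a limit $\rho\le\infty$. Approximating $F$ uniformly by polynomials, the same lemma gives
\begin{equation}\label{hol}
|F(x)|^{2\beta}(1-|x|^2)^sK_N(x;|F|^{2\beta}\lambda)\le\rho(x),\qquad N\ge1,\ x\in\mathbb D.
\end{equation}
Since $K_n(0;\mu)\le K_n(0;|F|^{2\beta}\lambda)$, it suffices to bound $c:=\rho(0)$.

An automorphism $T$ of $\mathbb D$ pulls the $(N,\lambda)$-gas back to the gas with measure $|T'|^{\beta(N-1)+s+2}\lambda$. Hence \eqref{hol} gives $\rho(Tx)|T'(x)|^2\le\rho(x)$. Applying this also to $T^{-1}$, we find $\rho=c(1-|z|^2)^{-2}$. Put
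\[
y=\frac{|z|^2}{1-|z|^2},\qquad r_N(y)=(1-|z|^2)^2\rho_N(z),\qquad m_N(y)=\int_0^yr_N.
\]
Then $r_N\uparrow c$, and $\rho_N\,dA$ becomes $r_N\,dy$ on radial functions.

Let $\psi(y)\ge0$ be decreasing, $C^1$ and compactly supported, and put $g(z)=z\psi(y)$. Write the two-point function as $\rho_N(z)\rho_N(w)-t_N(z,w)$. Then $t_N$ is symmetric, $t_N\ge0$ by \eqref{two}, and $\int t_N(z,w)\,dA(w)=\rho_N(z)$. Integration by parts in one particle (Ward's identity) gives
\[
\int\big(\psi+y(1+y)\psi'-sy\psi\big)r_N\,dy+\beta\iint\frac{g(z)}{z-w}\big(\rho_N(z)\rho_N(w)-t_N(z,w)\big)\,dA\,dA=0.
\]
By radial symmetry, the product term in the double integral equals $\int\psi m_Nr_N\,dy$. Writing $\psi_z,\psi_w$ for the values of $\psi$ at $z,w$, we have
\[
\re\frac{g(z)-g(w)}{z-w}=\frac{\psi_z+\psi_w}2+\frac{(\psi_z-\psi_w)(|z|^2-|w|^2)}{2|z-w|^2}\le\frac{\psi_z+\psi_w}2.
\]
After symmetrizing, it follows that $\re\iint g(z)t_N(z,w)/(z-w)\le\frac12\int\psi r_N\,dy$. Since $\beta/2\le1$, we obtain
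\begin{equation}\label{rad}
\beta\int\psi m_Nr_N\,dy\le\int\big(sy\psi-y(1+y)\psi'\big)r_N\,dy.
\end{equation}

Take first $\psi=(1-y)_+^4$, and put $J_N=\int_0^1(1-y)^3m_N^2\,dy$. The left side of \eqref{rad} equals $2\beta J_N$. The right side is at most
\[
(s+8)\int_0^1(1-y)^3r_N\,dy=3(s+8)\int_0^1(1-y)^2m_N\,dy\le3(s+8)J_N^{1/2}.
\]
So $J_N$ is bounded, and $c<\infty$. Letting $N\to\infty$ in \eqref{rad} now gives
\[
\beta c\int y\psi\,dy\le\int(1+(s+2)y)\psi\,dy.
\]
Replace $\psi(y)$ by $\psi(\eps y)$ and let $\eps\to0$ to get $\beta c\le s+2$.
\end{proof}

\subsection{Proof of Theorem \ref{upper}}
By Taylor's formula there is a holomorphic function $G$ on $D(p,\eta)$ such that
\begin{equation}\label{tay}
|Q-\re G|\le\Delta|z-p|^2,\qquad|\nabla(Q-\re G)|\le2\Delta|z-p|.
\end{equation}
Fix $r<\eta$, and put $s=\beta n\Delta r^2$ and $\mu=e^{-\beta nQ}dA$.

If $\beta\le1$, then on $D(p,r)$ we have
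\[
e^{-\beta nQ}\ge|e^{-nG/2}|^{2\beta}(1-|z-p|^2/r^2)^s,
\]
with equality at $p$. After scaling, Lemma \ref{hyp} gives $R_n^\beta(p)\le(s+2)/(\beta r^2)$.

If $\beta\ge1$, subharmonicity of $|Pe^{-nG/2}|^{2\beta}$ gives, for every polynomial $P$,
\[
\int|P|^{2\beta}d\mu\ge|P(p)|^{2\beta}e^{-\beta nQ(p)}\,\frac{1-e^{-s}}{\beta n\Delta}.
\]
By Lemma \ref{pauli}, $R_n^\beta(p)\le\beta n\Delta/(1-e^{-s})\le\beta n\Delta+r^{-2}$. In both cases \eqref{loc} follows as $r\to\eta$.

The passage from $S$ to $\C$ is Thoma's maximum principle \cite{T2}. Let $M=\sup_SR_n^\beta$. The function $K_n(\cdot\,;\mu)$ is an integral of logarithmically subharmonic functions and is $O(|z|^{2\beta(n-1)})$. Hence $\log(K_n/M)-\beta n\check Q$ is subharmonic off $S$, bounded above near infinity, and non-positive on $S$. It follows that
\begin{equation}\label{glob}
K_n(z;\mu)\le Me^{\beta n\check Q(z)},\qquad z\in\C,
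\end{equation}
which completes the proof. \qed

\section{Equicontinuity of the one-point functions}\label{seceq}

We prove Theorem \ref{equi}. Write $R=R_n^\beta$ and
\[
\ell=\tfrac14(\beta n\Delta+\eta^{-2})^{-1/2},\qquad M=\frac{\beta_+}{\beta\ell^2}.
\]
By \eqref{loc}, $R\le M$ on $D(p,2\ell)$. We must show that $|\nabla R(p)|\le CM/\ell$.

The function $R(z)$ is an integral of
\[
U(z)=\prod_{j=2}^n|z-z_j|^{2\beta}e^{-\beta nQ(z)}
\]
against a positive measure in $z_2,\dots,z_n$. Differentiation produces singularities $|z-z_j|^{2\beta-1}$, which are locally uniformly integrable. So $R$ is positive and $C^1$ in $D(p,\eta)$, and we may differentiate under the integral.

\emph{The case $\beta\ge1$.} This refines the Bernstein-type argument in \cite{AT}. With $G$ as in \eqref{tay}, put $g=e^{-nG/2}\prod(z-z_j)$. Then $U/|g|^{2\beta}$ lies between $e^{-1}$ and $e$ on $D(p,\ell)$, and it equals $1$ to first order at $p$. Let $A=\sup_{D(p,\ell/2)}|g|$ and $t=|g(p)|/A$. The Schwarz--Pick lemma gives $|g'(p)|\le2A(1-t^2)/\ell$. Since $2\beta t^{2\beta-1}(1-t)\le1$, we obtain
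\[
|\nabla U(p)|=2\beta|g(p)|^{2\beta-1}|g'(p)|\le\frac{4A^{2\beta}}\ell\le\frac C{\ell^3}\int_{D(p,\ell)}U\,dA,
\]
where the last step is the sub-mean inequality. Integrating over $z_2,\dots,z_n$ gives the claim.

\emph{The case $\beta\le1$.} The Berezin kernel $B(z,w)=R(w)-R_{n,2}^\beta(z,w)/R(z)$ has integral $1$ in $w$. By Theorem \ref{neg}, $0\le B(z,w)\le R(w)$. Differentiation gives
\[
\partial\log R(z)=-\beta n\,\partial Q(z)+\beta\int\frac{R(w)-B(z,w)}{z-w}\,dA(w).
\]
Let $z\in D(p,\ell)$. The integral over $D(p,2\ell)$ contributes at most $C\beta M\ell=C/\ell$. Outside that disc, the term with $B$ contributes at most $1/\ell$. Together with \eqref{tay}, this shows that
\[
|\nabla(\log R-H)|\le C/\ell\quad\text{on }D(p,\ell),
\]
where $H$ is the harmonic function
\[
H(z)=-\beta n\re G(z)+2\beta\int_{|w-p|\ge2\ell}\log|z-w|\,R(w)\,dA(w)+\mathrm{const}.
\]
Choose the constant so that $H(p)=\log R(p)$. Then $H\le\log M+C$ on $D(p,\ell)$, so Harnack's inequality gives $|\nabla H(p)|\le2\ell^{-1}(C+\log(M/R(p)))$. Therefore
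\[
|\nabla R(p)|\le\frac C\ell R(p)\Big(1+\log\frac M{R(p)}\Big)\le\frac{CM}\ell.\qed
\]

\section{Scaling limits}\label{seclim}

In this section $\beta\le1$ is fixed, and constants may depend on it. We work in the microscopic variable $u$. A \emph{system} $(V,n)$ is the $(n,e^{-\beta V}dA)$-gas. With $Q=V/n$, it has a droplet $S$, an equilibrium measure $\sigma$ (now normalized to mass $n$), and functions $\check V=n\check Q$ and $\zeta=V-\check V$.

All sequences of systems below have locally bounded and equicontinuous densities, by Theorems \ref{upper} and \ref{equi}. They are therefore tight. By Theorem \ref{neg}, the densities converge locally uniformly along every subsequence that converges in law, and the limit is the density of the limiting process.

Write $\calP'\preceq\calP$ if $\E'\phi(X)\le\E\phi(X)$ for all $f$ and all bounded $\phi$ as in Section \ref{comp}. We will use that
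\begin{equation}\label{eq}
\calP'\preceq\calP\ \text{ and equal densities}\quad\Longrightarrow\quad\calP'=\calP.
\end{equation}
Indeed, stochastically ordered variables with equal finite means have the same law. So the Laplace functionals agree.

\subsection{Nested droplets}
The next lemma combines Lemma \ref{cmp} with a peak polynomial. It is modelled on the use of the extremal property of Christoffel and Bergman functions at $\beta=1$; compare \cite{Be,Lu}. Put $A=2+2/\beta$.

\begin{lem}\label{nest}
Let $(V,n)$ and $(V',n')$ be sequences of systems, indexed by a parameter $L\to\infty$, which converge in law to $\calP$ and $\calP'$. Assume the following.
\begin{enumerate}
\item[(a)] The measure $\sigma-\sigma'$ has a non-negative, uniformly bounded density. This density is at least $1/2$ on a disc $D_0\subset D(0,L)$ with $\int_{D_0}dA=2A$.
\item[(b)] We have $n'\le L^2$, the one-point function of $(V',n')$ is at most $2$ on $S'$, and $\zeta'$ is uniformly bounded on each compact set.
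\item[(c)] There is a holomorphic $F$ on an open set $\Omega\subset D(0,L)$ with $|F|^2e^{V'-V}\le1$ on $\Omega$, and $|F|^2e^{V'-V}\to1$ locally uniformly in $\C$.
\item[(d)] There is $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $|\nabla\chi|\le1$, eventually equal to $1$ on each compact set, such that $\zeta'-\zeta\ge L^{1/4}$ on $\supp\nabla\chi$.
\end{enumerate}
Then $\calP'\preceq\calP$.
\end{lem}

\begin{proof}
Put $k(u)=\int_{D_0}\log|u-w|\,dA(w)$ and $U=\check V-\check V'-k$. By (a), $0\le\partial\dbar U\le C$, and $U=(n-n'-A)\log|u|^2+O(1)$ at infinity. Also $e^{k}\le L^C$ on $D(0,L)$, and $e^{-k}\le L^C(1+|u|^2)^{-A}$ on $\C$. By (c) and (d),
\[
|F\dbar\chi|^2e^{-U}\le|\dbar\chi|^2e^{\zeta-\zeta'+k}\le L^Ce^{-L^{1/4}}.
\]
H\"ormander's estimate \cite[Theorem 4.4.2]{H} provides a solution of $\dbar v=F\dbar\chi$ with
\[
\int|v|^2e^{-U}(1+|u|^2)^{-2}\,dA\le\int|F\dbar\chi|^2e^{-U}\,dA.
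\]
Thus $P=\chi F-v$ is entire. By the growth of $U$, it is a polynomial of degree at most $n-n'$.

On each disc of radius $1$ we can write $U=\re G+O(1)$ with $G$ holomorphic. The Cauchy--Pompeiu formula for $ve^{-G/2}$ then gives
\[
|v|^2e^{-U}\le L^Ce^{-L^{1/4}}(1+|u|^2)^2.
\]
Put $\delta=e^{-L^{1/4}/3}$ and $g=(1+|u|^2)^{-1/\beta}e^{-\check V'/2}$. Since $V\ge\check V$, we get $|v|e^{-V/2}\le\delta g$ almost everywhere for large $L$. Hence $W=|P|e^{-V/2}$ satisfies
\[
W\le e^{-V'/2}+\delta g\quad\text{on }\C,\qquad W=(1+o(1))e^{-V'/2}\quad\text{on }E:=\supp f.
\]

Let $\mu'=e^{-\beta V'}dA$. Define $\nu$ to be $W^{2\beta}dA$ on $E$ and $\max\{W^{2\beta}dA,\mu'\}$ off $E$. Distinguishing whether or not $\sqrt\delta\,g\le e^{-V'/2}$, we find
\[
|\nu-\mu'|\le o(1)\1_E\,\mu'+C\sqrt\delta\,\mu'+C\delta^\beta g^{2\beta}dA.
\]
In particular $\nu$ has order $n'$, and Lemma \ref{cmp}(ii) gives
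\[
\E_{n',\nu}\phi(X)\le\E_{n,e^{-\beta V}dA}\phi(X).
\]

Finally we replace $\nu$ by $\mu'$. Every measure on the segment from $\mu'$ to $\nu$ is at least $\mu'/2$. By Lemma \ref{cmp}(i), its function $K_{n'}$ is at most $2K_{n'}(\cdot\,;\mu')$. By (b) and \eqref{glob}, $K_{n'}(\cdot\,;\mu')\le2e^{\beta\check V'}$. So \eqref{d2} gives
\begin{align*}
|\E_{n',\nu}\phi(X)-\E_{n',\mu'}\phi(X)|&\le4\|\phi\|_\infty\int K_{n'}(\cdot\,;\mu')\,d|\nu-\mu'|\\
&\le o(1)+C(n'\sqrt\delta+\delta^\beta),
\end{align*}
which tends to $0$.
\end{proof}

\subsection{Two model systems}
Let $\rho_m$ be the density of the \emph{Ginibre system} $(|u|^2,m)$. By Theorem \ref{upper},
\begin{equation}\label{gin}
\rho_m\le e^{-\beta\zeta}\le e^{-\beta(|u|-\sqrt m)_+^2}.
\end{equation}
For a lower bound, put $\kappa=m-1+2/\beta$ and $\omega=(1+|u|^2/\kappa)^{-\kappa}\ge e^{-|u|^2}$. Under stereographic projection the $(m,\omega^\beta dA)$-gas is invariant under rotations of the sphere. Its density is therefore $(m/\kappa)(1+|u|^2/\kappa)^{-2}$. By Lemma \ref{cmp}(i), $\rho_m$ is at least $(e^{-|u|^2}/\omega)^\beta$ times this density. Hence
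\begin{equation}\label{toone}
\rho_m\to1\quad\text{locally uniformly as }m\to\infty.
\end{equation}

For an integer $a\ge1$, the \emph{annular system} $(|u|^2-a\log|u|^2,N)$ has droplet $\{a\le|u|^2\le a+N\}$. Let $\rho_{a,N}$ be its density, and put $b=\rho_{a+N}-\rho_{a,N}$. Lemma \ref{cmp}(i) with $P=u^a$ shows that $0\le b\le1$. By scaling,
\[
\int|u|^2\rho_{a,N}\,dA=\frac N\beta+\frac{N(N-1)}2+aN,
\]
and the same formula with $a=0$ applies to the Ginibre system. Therefore
\begin{equation}\label{mom}
\int b\,dA=a,\qquad\int|u|^2b\,dA=\frac a\beta+\frac{a(a-1)}2.
\end{equation}

\subsection{The bulk}
Fix a subsequential limit $\calP'$ of the Ginibre systems. Let $\calP$ be any subsequential limit in Theorem \ref{limits}(i), coming from $V(u)=nQ(p_n+u/\sqrt{n\Delta})$.

Take $V'=(1-1/m)|u|^2$, $n'=m$, $L=4\sqrt m$ and $\Omega=D(0,L)$. Let $\chi=1$ on $D(0,L/2)$. The systems $(V',m)$ are dilations of the Ginibre systems by factors tending to $1$, so they also converge to $\calP'$.

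For fixed $m$ and large $n$ we have $\Omega\subset S$. Moreover, uniformly on $\Omega$,
\[
\partial\dbar V\to1,\qquad V=\re G+|u|^2+o(1),
\]
with $G$ a quadratic polynomial depending on $n$. Choose $n$ large in terms of $m$, and let $F$ be $e^{G/2}$ times a suitable constant tending to $1$. On $\supp\nabla\chi$ we have $\zeta=0$ and $\zeta'\ge cL^2$. So Lemma \ref{nest} applies, and $\calP'\preceq\calP$.

The density of $\calP'$ is $1$ by \eqref{toone}, and that of $\calP$ is at most $1$ by \eqref{loc}. By \eqref{eq}, $\calP=\calP'$. This proves part (i).

\subsection{The edge}
Let $\calP$ be a subsequential limit in Theorem \ref{limits}(ii). The rescaled droplets converge locally to $\{\re u\le0\}$. Fix a subsequential limit $\calP_-$ of the systems $(|u+\sqrt m|^2,m)$. We will trap $\calP$ between $\calP_-$ and a limit of annular systems.

Let $d$ and $d'$ denote the distances to the droplets $S$ and $S'$. At a regular boundary we have $\Qeff=2\Delta\dist(\cdot,S)^2+O(\dist(\cdot,S)^3)$; see \cite[Section 1]{AT}. For the model systems the corresponding expansion is explicit. In both applications of Lemma \ref{nest} below, we fix $\eps\in(0,1)$, put $t=L^{1/3}$, and take $\chi=1$ on $\{d'\le t\}$ with support in $\{d'\le3t\}$. On $\{t\le d'\le3t\}$ we will have
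\[
\zeta=2d^2+O(1),\qquad\zeta'=2d'^2+O(1),\qquad d\le d'-\eps/2.
\]
Then $\zeta'-\zeta\ge\eps t$ there, which gives (d). Condition (b) follows from \eqref{loc}.

\emph{Lower comparison.} Let $V'=|u+\sqrt m+\eps|^2$, $n'=m$, $L=4\sqrt m$ and $\Omega=D(0,L)$. Let $(V,n)$ be the given system, with $n$ large in terms of $m$. Since $S'\subset\{\re u\le-\eps\}$, condition (a) and the inequality $d\le d'-\eps/2$ hold. Since $V-V'$ is harmonic on the disc $\Omega$, we can choose $F$ with $|F|^2=e^{V-V'}$. So the translate of $\calP_-$ by $-\eps$ is $\preceq\calP$. Letting $\eps\to0$ gives $\calP_-\preceq\calP$.

\emph{Upper comparison.} Now let $(V',n')$ be the given system, so $n'$ tends to infinity along the given subsequence. Take $L=C_1\sqrt{n'}$ with $C_1\ge1$ so large that $S'\subset D(0,L/2)$. Put $a=\lfloor cn'\rfloor$ and $\varrho=\sqrt a+\eps$. We choose $c>0$ so small that $D(\varrho,\varrho)$ is disjoint from $S'$ and contained in $D(0,L/2)$. Let
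\[
V=|u-\varrho|^2-a\log|u-\varrho|^2,
\]
with $\lceil4L^2\rceil$ particles. Its droplet contains $D(0,L)\setminus D(\varrho,\sqrt a)$. This gives (a), and also $d\le d'-\eps$ on $\{t\le d'\le3t\}$.

It remains to find $F$ on $\Omega=\{d'<4t\}$, where $V-V'$ is harmonic but may have periods. For this step we use the original variable $z$. Choose a point $q_j$, $j\ge1$, in each bounded component of the complement of the given droplet. On $\Omega$ we can write
\[
V-V'=\re G+\sum_{j\ge1}c_j\log|z-q_j|^2
\]
with $G$ holomorphic and $c_j$ real. Choose $q_0$ on the outer normal at $p$, so close to $p$ that $|z-q_0|^2\ge|p-q_0|^2+|z-p|^2/2$ on the droplet. Put
\[
k(z)=\sum_{j\ge1}(\lceil c_j\rceil-c_j)\log|z-q_j|^2+\re(\alpha z)-M\log|z-q_0|^2,
\]
where $\alpha\in\C$ is chosen to cancel the gradient of the sum at $p$. For a large integer $M$, independent of $n'$, we have $k\le k(p)$ on the droplet. The gradient of $k$ is uniformly bounded near the droplet, so $\sup_\Omega k=k(p)+o(1)$. By construction,
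\[
\exp(V-V'+k-\textstyle\sup_\Omega k)=|F|^2
\]
for a single-valued holomorphic $F$ on $\Omega$, and this $F$ satisfies (c).

Pass to a further subsequence along which the annular systems with $\eps=0$ converge to a process $\calP_+$. Lemma \ref{nest}, followed by $\eps\to0$, gives $\calP\preceq\calP_+$.

\emph{Equality of densities.} By rotational symmetry, the densities $\rho_\pm$ of $\calP_\pm$ depend only on $x=\re u$. We know that $\rho_-\le\rho_+$.

Let $T>0$. Since $\rho_m\le1$, its mass outside $D(0,\sqrt m-T)$ is at least $m-(\sqrt m-T)^2$. Divide by $2\sqrt m$ and use dominated convergence, justified by \eqref{gin}, to get
\begin{equation}\label{low}
\int_{-T}^\infty\rho_-\,dx\ge T.
\end{equation}
For the annular system centred at $0$, \eqref{mom} and $b\le1$ give
\[
\int_{|u|^2>a}(|u|^2-a)\,b\,dA\le\frac a\beta.
\]
So $b$ has mass at most $\sqrt a/(2\beta T)$ outside $D(0,\sqrt a+T)$. As $\rho_{a,N}\le1-b$, it follows that
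\[
\int_{D(0,\sqrt a+T)}\rho_{a,N}\,dA\le(\sqrt a+T)^2-a+\frac{\sqrt a}{2\beta T}.
\]
Dividing by $2\sqrt a$ and using Fatou's lemma, we obtain $\int_{-T}^\infty\rho_+\,dx\le T+1/(4\beta T)$. Hence
\[
\int_{-T}^\infty(\rho_+-\rho_-)\,dx\le\frac1{4\beta T}.
\]
Letting $T\to\infty$ shows that $\rho_+=\rho_-$. By \eqref{eq}, $\calP=\calP_-$. This completes the proof of Theorem \ref{limits}. \qed

\section{Concluding remarks}\label{concl}

\subsection{Sharpness}
For $n=1$ and $Q=|z|^2$ we have $R_1^\beta=\beta e^{-\beta|z|^2}$. For $\beta\ge1$ this attains the bound \eqref{loc}, and its gradient reaches $\sqrt{2/e}\,\beta^{3/2}$.

For $\beta\le1$, the constant $1$ in \eqref{loc} is attained in the limit \eqref{toone}. The edge density satisfies $\rho_-(x)\le e^{-2\beta x^2}$ for $x>0$, by Theorem \ref{upper}. Taking $T=2/\sqrt\beta$ in \eqref{low}, we see that $\rho_-\ge2/3$ somewhere in $[-T,0]$. Since $\rho_-(1/\sqrt\beta)\le e^{-2}$, its Lipschitz constant is at least $\sqrt\beta/6$.

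Finally, place two particles on the vertices of a square, with equal weights. Two given opposite vertices are both occupied with probability $2^\beta/(2^{\beta+1}+4)$. This exceeds $1/4$ exactly when $\beta>1$. Replacing the vertices by small discs shows that Theorem \ref{neg} fails for every $\beta>1$.

\subsection{Ward's equation}
It is asked in \cite[Section 6]{AT} whether a limiting Berezin kernel has integral $1$ and satisfies
\begin{equation}\label{weq}
\dbar_u\int\frac{B(u,v)}{u-v}\,dA(v)=B(u,u)-1-\frac1\beta\,\partial_u\dbar_u\log B(u,u).
\end{equation}
For $\beta\le1$ we can answer this in the bulk. We also obtain a perimeter law for the number variance; weaker bounds, valid for all $\beta$, are given in \cite{L1,LR}.

\begin{cor}\label{ward}
Let $\beta\le1$. The two-point function of $\calP_{\rm bulk}^\beta$ is $1-B(u,v)$, where $0\le B\le1$ depends only on $|u-v|$ and
\[
\int B(0,v)\,dA(v)=1,\qquad\int|v|^2B(0,v)\,dA(v)\le1/\beta.
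\]
The kernel $B$ satisfies \eqref{weq}. The number of points in a disc of radius $r$ has variance at most $2r/(\pi\sqrt\beta)$.
\end{cor}

\begin{proof}
The two-point function of the Ginibre system is the product of $\rho_m(v)$ and the conditional density at $u$ given a particle at $v$. By Lemma \ref{cmp}(i), both factors increase with $m$ and are at most $1$. Call the limit of the product $1-B(u,v)$. By Theorem \ref{neg} all correlation functions are at most $1$, so this limit is the two-point function of $\calP^\beta_{\rm bulk}$.

A translation multiplies the Gaussian weight by $|F|^{2\beta}$, with $F$ an exponential function. Approximating $F$ by its Taylor polynomials, as in \eqref{hol}, shows that no translation increases $1-B$. Hence $B$ is translation invariant, and it is clearly rotation invariant.

For $a=1$, the functions $b$ in \eqref{mom} converge boundedly to $B(0,\cdot)$ as $N\to\infty$. They have integral $1$ and second moment $1/\beta$, which gives the two integral statements. Both sides of \eqref{weq} vanish, by symmetry and because $B(u,u)=1$. For a disc $D$ of radius $r$, the variance equals
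\[
\int_D\int_{\C\setminus D}B\,dA\,dA\le\frac{2r}\pi\int|v|B(0,v)\,dA(v)\le\frac{2r}{\pi\sqrt\beta}.\qedhere
\]
\end{proof}

\end{document}
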